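\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\cX}{\mathcal X}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\bb}{\mathbf b}
\newcommand{\ee}{\mathbf e}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\p}{\partial}
\newcommand{\tphi}{\widetilde\phi}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Codimension one blow up for the harmonic map heat flow]{Codimension one blow up and generic regularity for the equivariant harmonic map heat flow}
\author{Claude}
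\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that finite time blow up is not generic for the $1$-equivariant harmonic map heat flow from the disk into the sphere, as predicted by van den Berg and Williams. The initial data leading to blow up lie on countably many Lipschitz sheets of codimension one, so that a generic solution is smooth for all time. There is no restriction on the energy or on the blow up rate. We also show that every singularity consists of a single bubble, of size $(T-t)^{k+o(1)}$ for some integer $k\ge1$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{General setting}
Let $B_\rho\subset\RR^2$ be the disk of radius $\rho$ centered at $0$, and let $B=B_1$. We study the harmonic map heat flow with values in $S^2\subset\CC\times\RR$:
\begin{equation}\label{hmf}
{\rm (HMF)}\quad\left\{\begin{array}{ll}
u_t=\Delta u+|\nabla u|^2u, & (x,t)\in B\times(0,T),\\
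u(x,t)=u_0(x), & t=0\ \text{ or }\ x\in\p B.
\end{array}\right.
\end{equation}
For $u_0\in C^1(\overline B;S^2)$, the standard theory of semilinear parabolic systems gives a unique maximal solution $u\in C([0,T);C^1)$, with $T=T(u_0)\le\infty$. It is smooth for $t>0$, and $\|u_t\|_{L^\infty}\lesssim t^{-1/2}$ for small $t$. The flow $(u_0,t)\mapsto u(t)$ is continuous on the open set $\{t<T(u_0)\}$ and of class $C^1$ for $t>0$. If $T<\infty$, then $\nabla u$ is unbounded as $t\to T$. The energy satisfies
\[
E(u;\Omega)=\frac12\int_\Omega|\nabla u|^2,\qquad \frac d{dt}E(u(t);B)=-\int_B|u_t|^2 .
\]
Singularities are caused by concentration of energy, by the work of Struwe \cite{St} and Chang \cite{Ch}.

\begin{theorem}[Small energy regularity \cite{St,Ch}]\label{th:eps}
For smooth boundary values, there is $\varepsilon_0>0$ with the following property. Let $0<\rho\le1$ and $\rho^2<t_0<T$. If $E(u(t);B\cap B_\rho(x_0))\le\varepsilon_0$ for $t_0-\rho^2\le t\le t_0$, then $|\nabla^ju|\le C_j\rho^{-j}$ on $(B\cap B_{\rho/2}(x_0))\times[t_0-\rho^2/4,t_0]$ for all $j\ge1$.
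\end{theorem}

The flow preserves the class of \emph{equivariant} maps
\[
u(re^{i\theta})=\big(e^{i\theta}V(r),\,v_3(r)\big),\qquad v=(V,v_3):[0,1]\to S^2 .
\]
We identify $u$ with the path $v$. Let $e_3=(0,1)$. Then $v(0)=\pm e_3$, and after a reflection we may suppose $v(0)=-e_3$. We fix a boundary value $\bb\in S^2$ and take as phase space the separable Banach manifold
\[
\cX=\{v\in C^1([0,1];S^2);\ v(0)=-e_3,\ v(1)=\bb\}.
\]
The equivariant harmonic maps of finite energy are the constants $\pm e_3$, the bubbles
\[
Q_p(r)=\Big(\frac{2pr}{r^2+|p|^2},\ \frac{r^2-|p|^2}{r^2+|p|^2}\Big),\qquad p\in\CC\setminus\{0\},
\]
and their mirror images under $v_3\mapsto-v_3$. We say that a solution is in the (Global) case if $T=\infty$ and in the (Blow up) case otherwise, and we set
\[
\cB=\{u_0\in\cX;\ T(u_0)<\infty\}.
\]

Most of the literature concerns the smaller \emph{corotational} class, where $V$ is real. There Chang, Ding and Ye \cite{CDY} found the first singular solutions, and blow up is a robust phenomenon. Van der Hout \cite{Ho} showed that only one bubble forms. Van den Berg, Hulshof and King \cite{BHK} formally derived the sizes $(T-t)^k|\log(T-t)|^{-2k/(2k-1)}$ for this bubble. Angenent, Hulshof and Matano \cite{AHM} proved an upper bound $o(T-t)$. Rapha\"el and Schweyer \cite{RS1,RS2} constructed solutions on $\RR^2$ with the predicted rates, and proved corotational stability for $k=1$.

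In the equivariant class the parameter $p$ is complex, so it has room to go around the origin. From matched asymptotics and numerical experiments, van den Berg and Williams \cite{BW} concluded that blow up should then have codimension one, and hence be unstable and not generic.

\subsection{Main result}
We prove this prediction for \eqref{hmf}. For $\bar v\in\cX$, let $T_{\bar v}\cX$ be the space of $C^1$ tangent fields along $\bar v$ which vanish at $r=0$ and $r=1$. We use the charts $\xi\mapsto(\bar v+\xi)/|\bar v+\xi|$. A \emph{Lipschitz sheet of codimension one} is the image under such a chart of a set
\[
\{y+\Psi(y,\sigma);\ y\in F_0,\ \sigma\in I\},
\]
where $T_{\bar v}\cX=F_0\oplus F$ with $F_0$ closed and $\dim F=2$, $I$ is a compact interval, and $\Psi:F_0\times I\to F$ is Lipschitz. This set is closed and meets each plane parallel to $F$ in a rectifiable curve. Hence a sheet is nowhere dense.

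\begin{theorem}[Blow up has codimension one]\label{th:main}
Let $\bb\in S^2$.
\begin{itemize}
\item[(i)] The set $\cB$ is contained in a countable union of Lipschitz sheets of codimension one. In particular, the data in the {\rm(Global)} case form a dense $G_\delta$ subset of $\cX$.
\item[(ii)] Suppose $\bb\ne e_3$. Then $\cX\setminus\cB$ is open and dense, and every global solution converges in $C^1$ to the unique harmonic map in $\cX$. Moreover, every noncontractible loop in $\cX$ meets $\cB$.
\end{itemize}
\end{theorem}

The proof requires a description of all singularities.

\begin{theorem}[Description of the (Blow up) case]\label{th:rate}
If $u_0\in\cB$, then there are a function $p(t)\in\CC\setminus\{0\}$, a constant $C$ and an integer $k\ge1$ such that, as $t\to T$,
\[
|v(r,t)-Q_{p(t)}(r)|\le Cr\quad\text{for }0\le r\le1,\qquad |p(t)|=(T-t)^{k+o(1)} .
\]
\end{theorem}

\noindent{\bf Comments on the result}
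\smallskip

\noindent\emph{1. Optimality.} We have $\pi_1(\cX)=\pi_2(S^2)=\mathbb Z$. So (ii) shows that blow up cannot be removed from one parameter families of data, and in this sense the codimension is exactly one. A topological argument of this kind already appears in \cite{BW}.

\smallskip
\noindent\emph{2. Previous codimension one constructions.} D\'avila, del Pino and Wei \cite{DPW} constructed singular solutions of \eqref{hmf} without symmetry, and showed that their one point blow up persists on a set of codimension one. Merle, Rapha\"el and Rodnianski \cite{MRR} obtained a codimension one set of blow up data for equivariant Schr\"odinger maps. Such constructions bound the size of the blow up set from below, near special solutions. Theorem \ref{th:main} bounds it from above, for all data in $\cX$. To our knowledge, it was not previously known that $\cB$ has empty interior.

\smallskip
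\noindent\emph{3. Origin of the method.} The central idea is due to Martel, Merle, Nakanishi and Rapha\"el \cite{MMNR}, who constructed the threshold manifold for the critical gKdV equation. They compare two threshold solutions, each in its own frame. The degenerate component of the difference is almost conserved and vanishes at the final time, while a weighted energy controls the rest. The degenerate component is therefore a Lipschitz function of the others. Here the degenerate component is the bubble parameter $p$. It has two real dimensions, and the frame depends only on the blow up time, which leaves one constraint.

\smallskip
\noindent\emph{4. Other ingredients.} The field $w$ defined below is the usual antiholomorphic derivative. See Gustafson, Nakanishi and Tsai \cite{GNT} for its use under equivariance, and Song and Waldron \cite{SW} for the parabolic inequality satisfied by its modulus. The law \eqref{law} is a crude form of the reduced equations of \cite{BHK,BW,DPW}. Zero numbers and backward uniqueness are classical tools in genericity questions. For generic singularities of other parabolic flows, see Herrero and Vel\'azquez \cite{HV}, Sz\'ekelyhidi \cite{Sz}, and Daniels-Holgate, Hershkovits and Sz\'ekelyhidi \cite{DHS}.

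\smallskip
\noindent\emph{5. Remaining questions.} The predictions of \cite{BW} also concern data without symmetry and the Landau--Lifshitz--Gilbert equation. We treat neither, since we use Sturm's theorem and the maximum principle. We do not prove that the sheets are $C^1$, and we do not identify the logarithmic factor in the rate.

\subsection{Notation}
We write $D_r,D_t$ for the covariant derivatives along $v$. On radial functions, $\Delta=\p_r^2+r^{-1}\p_r$ unless another dimension is specified. We set
\[
\ee=e_3-v_3v,\qquad w=(W,w_3)=v_r-\frac{\ee}{r},\qquad q=(1+v_3)W-w_3V,\qquad \phi=\frac{rV}{1+v_3}.
\]
Thus $v(r,t)=Q_{\phi(r,t)}(r)$ wherever $v\ne-e_3$, with the convention $Q_0=e_3$. In the (Blow up) case, we put
\[
\tau=T-t,\qquad L=|\log\tau|,\qquad \cC_\tau=B_{\sqrt\tau}\times(T-\tau,T).
\]
The notation $a\asymp b$ means $a\lesssim b\lesssim a$.

Let $H_{n,j}(r,t)$ be the radial caloric polynomial on $\RR^n\times\RR$ which is homogeneous of parabolic degree $2j$ and satisfies $H_{n,j}(0,t)=(-t)^j$. These polynomials span the radial caloric polynomials. The function $H_{n,j}(\cdot,-1)$ is a multiple of a Laguerre polynomial in $r^2/4$, and it changes sign $j$ times on $(0,\infty)$.

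\subsection{Sketch of the proof of Theorem \ref{th:main}}
\

\smallskip
{\it -- Decomposition and estimates.} In Section 2 we show that $w$ is bounded for every solution. This excludes bubble trees and makes $\phi$ a regular coordinate near the singularity, with $p(t)=\phi(0,t)$. In the parabolic region, $W$ is asymptotically caloric. A zero number argument shows that it does not vanish to infinite order at $(0,T)$. Hence it is asymptotic to a multiple of some $H_{2,j}$. Since $H_{2,j}(0,t)\ne0$ for $t<0$, this bounds $|p|$ from below in terms of the size of $w$.

\smallskip
{\it -- Construction of the Lipschitz sheets.} In Section 3 we take two singular solutions and translate them in time so that they blow up together. We split $\phi_1-\phi_2$ into a constant, of squared weighted norm $X$, and a remainder, of squared weighted norm $Y$. For some $\kappa>0$, the quantity $\tau^{-\kappa/2}(X-Y)$ is nondecreasing in time, and $X\lesssim\tau^\kappa$. Hence $X\le Y$. Backward uniqueness transfers this inequality to the initial data.

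\smallskip
{\it -- Global solutions.} Part (ii) is proved in Section 4, from the bound on $w$ and an energy gap.

\section{Decomposition and estimates for the (Blow up) case}

In this section, constants may depend on the solution.

\subsection{First order formulation and a priori bound}
By equivariance, $E(u;B\cap B_\rho(x))\lesssim\rho/|x|$ for $\rho\le|x|/2$. So Theorem \ref{th:eps} gives, for each $t_1\in(0,T)$,
\begin{equation}\label{away}
|\nabla^ju|\le C_jr^{-j}\quad\text{on }B\times[t_1,T).
\end{equation}
We have $|\ee|=|V|$ and $|w_3|=|w\cdot\ee|\le|V||w|$. Moreover $|\nabla u|^2=|w|^2+\frac2r\p_rv_3$, and so
\begin{equation}\label{bog}
E(u;B_\rho)=\pi\int_0^\rho|w|^2r\,dr+2\pi(1+v_3(\rho)),\qquad r\p_rv_3=1-v_3^2+rw_3 .
\end{equation}
For $0<t<T$, the functions $V/r$, $v_3$ and $|w|^2$ are smooth and radial on $\overline B$, and $w=O(r^2)$ at $r=0$.

Equation \eqref{hmf} reads $v_t=D_rv_r+r^{-1}v_r+r^{-2}v_3\ee$. Using $D\ee=-v_3\,dv$, we find
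\begin{equation}\label{first}
v_t=D_rw+\frac{1-v_3}rw,\qquad D_tw=\Big(D_r+\frac{v_3}r\Big)v_t=D_r^2w+\frac1rD_rw-\cV w,
\end{equation}
where, since $|V|^2\le2(1-v_3)$,
\begin{equation}\label{pot}
\cV=\frac{2(1-v_3)}{r^2}+\frac{w_3}r\ \ge\ \frac{1-v_3}{r^2}-\frac{|w|^2}2 .
\end{equation}
It follows that, in the weak sense,
\begin{equation}\label{sub}
(\p_t-\Delta)|w|\le-\cV|w|,\qquad (\p_t-\Delta)|w|^2+\frac12|v_t|^2\le|w|^4 .
\end{equation}

Next, $D_rw=w_r+(|w|^2+w_3/r)v$ and $V_r=W-v_3V/r$. Inserting these identities and \eqref{bog} into \eqref{first}, the terms containing $1/r$ cancel and we obtain
\begin{equation}\label{flux}
(1+v_3)V_t-V\p_tv_3=q_r+|w|^2V .
\end{equation}
Since $q(0,t)=0$, this gives, for $0<t'<t''<T$,
\begin{equation}\label{moment}
\Big[\int_0^\rho(1+v_3)V\,dr\Big]_{t'}^{t''}=\int_{t'}^{t''}q(\rho,t)\,dt+\int_{t'}^{t''}\!\!\int_0^\rho\big(|w|^2+2\p_tv_3\big)V\,dr\,dt .
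\end{equation}

\begin{lemma}[Stationary limits]\label{le:stat}
Let $u_n$ be smooth equivariant solutions for $-1\le t\le0$, defined on $B$ or on disks exhausting $\RR^2$, with $v_n(0,t)=-e_3$. Suppose that their energies and $\|w_n\|_{L^\infty}$ are bounded, that $\iint|\p_tu_n|^2\to0$, and that $u_n\to u_\infty$ in $C^2_{loc}$ away from $r=0$. Then $w_\infty\equiv0$.
\end{lemma}

\begin{proof}
The limit is a time independent harmonic map of finite energy. For such a map, $r^2|v_r|^2-|V|^2$ and $r\Im(\overline VV_r)$ are constant, and they vanish because the energy is finite. So the limit is a constant, some $Q_p$, or the mirror image of some $Q_p$. In the first two cases $w_\infty=0$. In the third case, $q_\infty(\rho)\to8/\bar p\ne0$ as $\rho\to0$.

However, $\int|V_n|^2r^{-1}dr$ is bounded by the energy. Thus \eqref{moment} and the Cauchy--Schwarz inequality give $|\int_{-1}^0q_n(\rho,t)dt|\le C\rho+o(1)$. Hence $|q_\infty(\rho)|\le C\rho$, which excludes the third case.
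\end{proof}

\begin{lemma}\label{le:w}
For every $u_0\in\cX$ and $t_1\in(0,T)$, the field $w$ is bounded on $B\times[t_1,T)$. This holds whether $T$ is finite or not.
\end{lemma}

\begin{proof}
Otherwise there are $t_n\to T$ and $r_n$ such that
\[
|w(r_n,t_n)|=\max_{\overline B\times[t_1,t_n]}|w|=:\rho_n^{-1}\to\infty .
\]
By \eqref{away}, $r_n\le C\rho_n$, and a subsequence of $u_n(x,t)=u(\rho_nx,t_n+\rho_n^2t)$ satisfies the assumptions of Lemma \ref{le:stat}, with $|w_n|\le1$. By dominated convergence, $\int_{-1}^0\int_{B_{C+1}}|w_n|^2\to0$. Since $(\p_t-\Delta)|w_n|^2\le|w_n|^2$ and $|w_n(r_n/\rho_n,0)|=1$, this contradicts the mean value inequality.
\end{proof}

\subsection{The coordinate $\phi$ and two linear facts}
Where $v\ne-e_3$, a tangent variation $\xi=(\Xi,\xi_3)$ of $v$ produces the variation
\begin{equation}\label{dphi}
\delta\phi=r\,\frac{(1+v_3)\Xi-\xi_3V}{(1+v_3)^2},\qquad |\delta\phi|=\frac{r^2+|\phi|^2}{2r}\,|\xi| .
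\end{equation}
In this correspondence $\ee$ gives $-\phi$. Therefore $w$ gives $\phi_r$, and $v_t$ gives $\phi_t$. With $m_\phi=r^3(r^2+|\phi|^2)^{-2}$, equation \eqref{flux} becomes $m_\phi\phi_t=(m_\phi\phi_r)_r+|w|^2V/4$, that is,
\begin{equation}\label{eqphi}
\phi_t=\phi_{rr}+\frac{d(r,\phi)}r\phi_r-\frac{2\bar\phi\,\phi_r^2}{r^2+|\phi|^2},\qquad d(r,\phi)=3-\frac{4r^2}{r^2+|\phi|^2}.
\end{equation}

We shall use two known facts. Let $a$ be a bounded radial function. Let $U$ be a nontrivial radial classical solution of $U_t=\Delta U+aU$ in the unit ball of $\RR^4$ for $t'<t<t''$, with constant boundary value.
\begin{itemize}
\item[(F1)] The number of sign changes of $U(\cdot,t)$ on $(0,1)$ is finite and nonincreasing in $t$. It drops strictly across any time at which $U=U_r=0$ at some $r\in[0,1]$. See \cite{An,CP}.
\item[(F2)] If the boundary value is zero, there are $j\ge0$ and $h\ne0$ such that
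\[
U(r,t)=hH_{4,j}(r,t-t'')+o\big((r^2+t''-t)^j\big)\quad\text{as }(r,t)\to(0,t'').
\]
\end{itemize}
Indeed, for (F2), the only alternative is that $U$ vanishes to infinite order at $(0,t'')$, by \cite{AV,Ha}. This would imply $U(\cdot,t'')\equiv0$ by \cite{EF}, and then $U\equiv0$ by backward uniqueness \cite{LM}.

\subsection{Sharp estimates}

\begin{proposition}[Estimates in the (Blow up) regime]\label{pr:est}
Let $u_0\in\cB$. There are integers $k\ge1$ and $K\ge3$, with $T>1/K$, such that the following holds for $0<\tau\le1/K$.

\noindent{\em (i) Decomposition.} We have $|\nabla u|\le K/r$ on $B$. The function $\phi$ is smooth on $\{r\le1/K\}$. On this set, with $p(t)=\phi(0,t)$,
\begin{equation}\label{est1}
0<|p|\le\tau,\qquad|\phi_r|\le Kr .
\end{equation}
{\em (ii) Refined estimate.} For $r\le\min(\sqrt\tau,1/K)$,
\begin{equation}\label{est2}
|\phi_r|\le K\,\frac{\sqrt L}{\tau}\,r\,|p|^{\frac12}(r+|p|)^{\frac12}.
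\end{equation}
{\em (iii) Rate.} As $\tau\to0$, $|p|=\tau^{k+o(1)}$.
\end{proposition}

Theorem \ref{th:rate} follows, because $|Q_\phi(r)-Q_p(r)|\le2|\phi-p|/r$.

\begin{proof}
All times below are close to $T$. By Lemma \ref{le:w}, $|w|\le K_0$ for some $K_0\ge1$. Let $R_0=1/(2K_0)$.

\medskip
{\bf Step 1.} The scale of the bubble.
By \eqref{bog}, $\p_rv_3>0$ at any zero of $v_3(\cdot,t)$ in $(0,R_0]$. So there is at most one such zero. We call it $\la(t)$ when it exists.

Since $T<\infty$, Theorem \ref{th:eps} and \eqref{away} give $t_n\to T$ and $\rho_n\to0$ with $E(u(t_n);B_{\rho_n})>\varepsilon_0$. The first identity in \eqref{bog} yields $1+v_3(\rho_n,t_n)\gtrsim1$. The second one then shows that $\la(t_n)$ exists and that $\la(t_n)\lesssim\rho_n$.

The same differential equation gives, locally uniformly in $y>0$,
\begin{equation}\label{shape}
v_3(\la(t)y,t)\to\frac{y^2-1}{y^2+1}\quad\text{as }\la(t)\to0 .
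\end{equation}
Suppose that $\la(t')$ is small and that $v_3(\cdot,t'')$ has no zero in $[\la(t')/2,2\la(t')]$. Then \eqref{shape} implies $\|u(t')-u(t'')\|_{L^2}\ge c_1\la(t')$ for some constant $c_1>0$. Put $\delta(t)=(\int_t^T\|u_t\|_{L^2}^2)^{1/2}$, which is positive and tends to $0$. For $t',t''\ge t$ and $\la(t')$ small, we deduce
\begin{equation}\label{slow}
\delta(t)|t'-t''|^{\frac12}<c_1\la(t')\quad\Longrightarrow\quad\la(t'')\text{ exists and lies in }[\la(t')/2,\,2\la(t')].
\end{equation}

Given $t$, let $\rho=2\delta(t)\sqrt\tau/c_1$, and choose $t_n>t$ with $\la(t_n)<\rho/2$. By \eqref{slow} with $t''=t_n$, the function $v_3(\rho,\cdot)$ has no zero on $[t,T)$. It is positive at $t_n$, hence at $t$. Therefore $\la(t)$ exists and
\begin{equation}\label{typeII}
\la(t)=o(\sqrt\tau).
\end{equation}

{\bf Step 2.} Regularity of $\phi$.
Fix $t$ and write $\la=\la(t)$. By \eqref{slow}, $\la(t')\in[\la/2,2\la]$ for $t-\la^2\le t'\le t$. By \eqref{bog} and \eqref{shape}, the energy in $B_{\vartheta\la}$ is at most $\varepsilon_0$ at these times, for a small constant $\vartheta$. So Theorem \ref{th:eps} and \eqref{away} give $|\nabla u|\lesssim1/\la$ for $t-\la^2/2\le t'\le t$. At these times, $|V|\lesssim r/\la$ and $1+v_3\lesssim r^2/\la^2$, and so $\cV\ge4r^{-2}-C\la^{-2}$.

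By \eqref{sub}, the bounded function $g=|w|/r^2$ then satisfies
\[
g_t\le g_{rr}+\frac5rg_r+C\la^{-2}g .
\]
The mean value inequality in $\RR^6$ yields
\[
|w(r,t)|\lesssim\frac{r^2}{\la^2}S(t)\quad\text{for }r\le\la,\qquad\text{where }\ S(t)=\sup_{B_{2\la}\times[t-\la^2,t]}|w|\le K_0 .
\]
Now $|\phi(\la,t)|=\la$, and $|\phi_r|=(r^2+|\phi|^2)|w|/(2r)$ by \eqref{dphi}. Integrating inward from $r=\la$, a continuity argument shows that $\phi$ stays finite, with $|\phi-\phi(\la,t)|\lesssim\la^2$ on $(0,\la]$. On $[\la,R_0]$ we have $v_3\ge0$, that is, $|\phi|\le r$. Hence
\begin{equation}\label{phir}
|\phi_r|\lesssim rS(t)\quad\text{for }r\le\la,\qquad|\phi_r|\le r|w|\quad\text{for }\la\le r\le R_0 .
\end{equation}
In particular $p(t)=\phi(0,t)$ exists, $|p|=\la(1+O(\la))$, and $V_r(0,t)=2/\bar p$. The formula $\phi=r(1-v_3)/\overline V$ shows that $\phi$ is smooth at $r=0$. We also obtain, for $r\le R_0$,
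\begin{equation}\label{Vbd}
|\phi-p|\lesssim r^2,\qquad|V|\le\frac{2|\phi|}r\lesssim\frac\la r+r,\qquad|\nabla u|\le|w|+\frac{2|V|}r\lesssim1+\frac{\la}{r^2}.
\end{equation}

{\bf Step 3.} The law of $p$. Set
\[
A(\tau)=\Big(\tau^{-2}\iint_{\cC_\tau}|w|^2dx\,dt\Big)^{\frac12},\qquad\bar A(\tau)=\sup_{\cC_{4\tau}}|w| .
\]
The function $A$ is continuous and bounded, and $\tau A(\tau)$ is nondecreasing. By \eqref{sub} and the mean value inequality, $\bar A(\tau)\lesssim A(8\tau)$. We claim that for each fixed $\eta\in(0,1]$, as $\tau\to0$,
\begin{equation}\label{law}
(2+o(1))\,p(t)\log\frac{\tau}{\la^2}=-\int_t^Tq(\eta\sqrt\tau,t')\,dt'+\big(O(\eta^2)+o(1)\big)\tau\bar A(\tau),
\end{equation}
where the constant in $O(\eta^2)$ does not depend on $\eta$.

We apply \eqref{moment} with $\rho=\eta\sqrt\tau$, between $t$ and a time tending to $T$. We have $(1+v_3)V=4m_\phi\phi$, which is Lipschitz in $\phi$ with constant $C/r$. By \eqref{phir}, $|\phi-p|\lesssim\bar Ar^2$ for $r\le\rho$. So at each time in $[t,T)$,
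\[
\int_0^\rho(1+v_3)V\,dr=2p\log\Big(1+\frac{\rho^2}{|p|^2}\Big)+O\big(|p|+\bar A\rho^2\big).
\]
The terms containing $p$ vanish at the final time. In view of \eqref{typeII}, it remains to show that the double integral in \eqref{moment} is $o(\tau\bar A)$.

First, $\iint|w|^2|V|\,dr\,dt\le K_0\tau^{3/2}\bar A$. Next, multiply the second inequality in \eqref{sub} by the Green function $\Gamma=\log(2\sqrt\tau/r)$ and integrate over $B_{2\sqrt\tau}\times(t,T)$. This gives
\[
\int_t^T\!\!\int_0^{2\sqrt\tau}|v_t|^2\,\Gamma\,r\,dr\,dt'\lesssim\tau\bar A^2 .
\]
For $0<\vartheta<1$ and $t'\ge t$, the energy bound, \eqref{typeII} and \eqref{Vbd} give
\[
\int_0^{\sqrt\tau}\frac{|V|^2}{r\Gamma}dr\lesssim\frac1{\log(2/\vartheta)}+\int_{\vartheta\sqrt\tau}^{\sqrt\tau}\frac{|V|^2}rdr=\frac1{\log(2/\vartheta)}+o(1).
\]
So the left side tends to $0$, uniformly in $t'$. By the Cauchy--Schwarz inequality, $\iint|v_t||V|\,dr\,dt=o(\tau\bar A)$. This proves \eqref{law}. Taking $\eta=1$, we get
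\begin{equation}\label{upper}
\la=o(\tau\bar A(\tau)),\qquad\text{and in particular }\ \la=o(\tau).
\end{equation}
This completes the proof of (i).

\medskip
{\bf Step 4.} Finite order of vanishing.
Suppose, for a contradiction, that $A(\tau)=O(\tau^N)$ for every $N$. By \eqref{phir}, \eqref{Vbd} and \eqref{upper},
\begin{equation}\label{flat}
V(y\sqrt\tau,t)=O(\tau^N)\quad\text{for all }y>0\text{ and all }N .
\end{equation}

For $\omega\in\RR$, the function $U^\omega=\Re(e^{-i\omega}V)/r$ solves $U_t=\Delta U+|\nabla u|^2U$ in the unit ball of $\RR^4$, with constant boundary value. By (F1), for $t$ near $T$ it either vanishes identically or has only simple zeros. In the second case, $U^\omega(0,t)=2\Re(e^{-i\omega}p)/|p|^2$ does not vanish. Taking $\omega=0$ and $\omega=\pi/2$, we see that $p(t)$ stays in a closed quadrant. Choose $\omega$ so that $\Re(e^{-i\omega}p)\ge|p|/\sqrt2$, and put $U=U^\omega$. By \eqref{Vbd} and \eqref{away}, there are $c_0,C_0>0$ such that
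\[
U>0\quad\text{for }r^2\le c_0\la,\qquad|\nabla u|^2\le C_0\quad\text{for }r^2\ge c_0\la .
\]
Let $N_0$ be the number of sign changes of $U(\cdot,t)$ for $t$ near $T$.

Put $a=\min(|\nabla u|^2,C_0)$. The radial solutions of $Z_t=\Delta Z+aZ$ in the unit ball of $\RR^4$ for $T/2<t<T$, with zero boundary value, form an infinite dimensional space. By (F2), each nonzero solution has a finite order $j$. Raising the order by one imposes at most one linear condition. So there is a solution $Z$ of order $j>N_0$, which we normalize by $h=1$. Since $\la=o(\tau)$, we have $Z>0$ on $\{r^2\le c_0\la\}$ for $t$ near $T$.

Fix such a time $t_0$. For small $\epsilon>0$, the function $U_\epsilon=U+\epsilon Z$ has $N_0$ sign changes at $t_0$, because the zeros of $U(\cdot,t_0)$ are simple. It satisfies
\[
(\p_t-\Delta)U_\epsilon=aU_\epsilon+(|\nabla u|^2-a)U .
\]
Wherever the last term is not zero, we have $0<U<U_\epsilon$. So the right side equals $\tilde aU_\epsilon$, where $\tilde a$ is bounded on compact time intervals before $T$. By (F1), $U_\epsilon$ has at most $N_0$ sign changes for $t\ge t_0$. But \eqref{flat} gives $\tau^{-j}U_\epsilon(y\sqrt\tau,t)\to\epsilon H_{4,j}(y,-1)$, and this limit has $j>N_0$ sign changes. This is the desired contradiction.

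\medskip
{\bf Step 5.} Quantization.
By Step 4, $A>0$, and there is a least integer $j\ge0$ such that $\tau^{-j-1/2}A(\tau)$ is unbounded as $\tau\to0$. Then $\tau^{-j+1/2}A(\tau)$ is bounded.

For $H=\sum_{i\le N}h_iH_{2,i}$ with $h_i\in\CC$, define $A_H$ in the same way as $A$, with $H$ in place of $w$ and $T=0$. Then $A_H(\sigma)\asymp\sum|h_i|\sigma^i$, with constants depending only on $N$.

\begin{claim}\label{cl:comp}
Suppose that $\tau_n\to0$, $\sigma_n\to\infty$, and $A(\sigma\tau_n)\le C\sigma^\beta A(\tau_n)$ for $1\le\sigma\le\sigma_n$. Then the functions $w(\sqrt{\tau_n}\,r,T+\tau_nt)/A(\tau_n)$ are uniformly bounded on bounded sets. A subsequence converges, locally uniformly in $\{r>0,\,t<0\}$, to $(H,0)$ with $H=\sum_{i\le\beta}h_iH_{2,i}$. Along it, $A(\sigma\tau_n)/A(\tau_n)\to A_H(\sigma)$ for all $\sigma>0$.
\end{claim}

Indeed, the bound follows from $\bar A(\tau)\lesssim A(8\tau)$. By \eqref{away}, \eqref{typeII} and \eqref{Vbd}, the rescaled maps converge smoothly to $e_3$ away from $r=0$. So the coefficients of the second equation in \eqref{first} converge there to those of the heat equation. Parabolic estimates give a horizontal limit $(H,0)$ which is caloric for $r>0$. Since $H$ is locally bounded and the dimension is two, the singularity at $r=0$ is removable. The Liouville theorem gives the form of $H$. The last assertion follows by dominated convergence.

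\smallskip
Fix a small $\tau_1$ and let $A_+(\tau)=\tau^{-j-1/2}A(\tau)$. We call $\tau$ a \emph{record} if $A_+(\tau)=\max_{[\tau,\tau_1]}A_+$. Choose $\vartheta\in(0,1)$ such that $A_H(\vartheta)\ge2\vartheta^{j+1/2}A_H(1)$ for all $H=\sum_{i\le j}h_iH_{2,i}$. By Claim \ref{cl:comp}, every small record $\tau'$ satisfies $A_+(\vartheta\tau')>A_+(\tau')$.

Given a small $\tau$, let $\tau'$ maximize $A_+$ on $[\tau,\tau_1]$. It is a record, and it is small because $A_+$ is unbounded. Hence $\vartheta\tau'<\tau\le\tau'$. Since $\tau^{j+3/2}A_+(\tau)$ is nondecreasing, we get $A_+(\tau)\ge\vartheta^{j+3/2}A_+(\tau')$. Thus
\begin{equation}\label{doub1}
A(\sigma\tau)\lesssim\sigma^{j+\frac12}A(\tau)\quad\text{for }1\le\sigma\le\tau_1/\tau .
\end{equation}

We also have
\begin{equation}\label{doub2}
A(\sigma\tau)\lesssim\sigma^{j-\frac12}A(\tau)\quad\text{for }0<\sigma\le1 .
\end{equation}
To see this, let $A_-(\tau)=\tau^{-j+1/2}A(\tau)$, which is bounded. If \eqref{doub2} fails, there are $\tau_n\to0$ with $\sup_{(0,\tau_n]}A_-\ge nA_-(\tau_n)$. Choose $\tau_n'\le\tau_n$ at which $A_-$ exceeds half of this supremum. Since $\tau A(\tau)$ is nondecreasing, $\tau_n/\tau_n'\to\infty$. Claim \ref{cl:comp}, applied to $\tau_n'$, gives $H$ with $A_H(1)=1$ and $A_H(\sigma)\le2\sigma^{j-1/2}$ for all $\sigma>0$. No polynomial has these properties.

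By \eqref{doub1} and \eqref{doub2}, Claim \ref{cl:comp} applies to every sequence $\tau_n\to0$. Each limit has the form $hH_{2,j}$, where $|h|>0$ is fixed by $A_H(1)=1$. Hence $A(\sigma\tau)/A(\tau)\to\sigma^j$, and so
\[
A(\tau)=\tau^{j+o(1)},\qquad\bar A(\tau)\lesssim A(\tau).
\]
Divide \eqref{law} by $\tau A(\tau)$, pass to the limit along a subsequence, and then let $\eta\to0$. The rescaled $q$ tends to $2hH_{2,j}$, and $\int_{-1}^0H_{2,j}(0,t)dt=1/(j+1)$. We obtain
\[
\frac{\la\log(\tau/\la^2)}{\tau A(\tau)}\to\frac{|h|}{j+1}.
\]
Together with \eqref{typeII}, this proves (iii) with $k=j+1$. It also gives
\begin{equation}\label{lower}
\la\asymp\frac{\tau A(\tau)}L,\qquad\bar A(\tau)\lesssim\frac{\la L}{\tau}.
\end{equation}

{\bf Step 6.} Proof of (ii).
We show that $w$ is smaller than $\bar A$ by a factor $\sqrt L$ at the scale of the bubble. Fix $t_*=T-\tau$, and put $\la_*=\min_{[t_*-\tau,t_*]}\la$ and $\rho=\sqrt\tau/L^2$. By Step 5, $\la_*\asymp\la(t_*)$ and $\log(\rho/\la_*)\asymp L$. By \eqref{pot} and \eqref{sub}, the function $g=e^{-K_0^2(t-t_*+\tau)}|w|$ satisfies
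\[
g_t\le\Delta g-r^{-2}\mathbf 1_{r<\la_*}\,g,\qquad g\le\bar A(\tau),\qquad\text{on }B_\rho\times[t_*-\tau,t_*].
\]
Consider the $C^{1,1}$ function
\[
\Phi(r)=1+\frac{r^2}{4\la_*^2}\quad(r\le\la_*),\qquad\Phi(r)=\frac54\Big(1+\frac45\log\frac r{\la_*}\Big)^{\frac12}\quad(r\ge\la_*).
\]
The quotient $(-\Delta\Phi+r^{-2}\mathbf 1_{r<\la_*}\Phi)/\Phi$ is at least $1/(5\la_*^2)$ for $r<\la_*$. For $r>\la_*$ it equals $\frac4{25}r^{-2}(1+\frac45\log\frac r{\la_*})^{-2}$. So on $(0,\rho]$ it is at least $\nu=cL^2/\tau$, for some $c>0$. The maximum principle gives
\[
g(r,t)\le\bar A\,\Phi(r)\Big(\frac1{\Phi(\rho)}+e^{-\nu(t-t_*+\tau)}\Big).
\]
Since $\Phi(\rho)\asymp\sqrt L$, we obtain, for $t_*-\tau/2\le t\le t_*$ and $r\le\rho$,
\[
|w|\lesssim\frac{\bar A}{\sqrt L}\Big(\log\Big(2+\frac r{\la_*}\Big)\Big)^{\frac12}\lesssim\frac{\sqrt L}\tau\,\la_*^{\frac12}(r+\la_*)^{\frac12},
\]
where we used \eqref{lower}. For $\rho\le r\le\sqrt\tau$, the same bound follows from $|w|\le\bar A$. Now \eqref{phir} gives \eqref{est2}.
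\end{proof}

\section{Construction of the Lipschitz sheets}

Let $\cB_K$ be the set of $u_0\in\cB$ for which $T>1/K$ and parts (i) and (ii) of Proposition \ref{pr:est} hold with the integer $K$. Then $\cB=\bigcup_K\cB_K$. In this section we fix $K$, and we put $R=1/K$ and
\[
\Theta(u)=\big(\phi|_{(0,R)},\ u|_{B\setminus B_R}\big)\in\mathcal H:=L^2((0,R),r^3dr)\times L^2(B\setminus B_R).
\]

\subsection{Estimate of the difference}
The next proposition is the analogue of the difference estimate of \cite{MMNR}.

\begin{proposition}\label{pr:diff}
There are $\tau_K\in(0,1/K]$ and $C>0$, depending only on $K$, with the following property. Let $u_1,u_2$ be solutions with data in $\cB_K$ and blow up times $T_1,T_2$. Then for every constant $z\in\CC$,
\begin{equation}\label{cone}
|z|\le\frac{C}{|p_1(T_1-\tau_K)|^2}\,\big\|\Theta(u_1(T_1-\tau_K))-\Theta(u_2(T_2-\tau_K))-(z,0)\big\|_{\mathcal H}.
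\end{equation}
\end{proposition}

\begin{proof}
We translate each solution in time so that both blow up at $t=0$. Thus $\tau=-t$. We work with $\tau\le\tau_K$, where $\tau_K$ is small. Implicit constants depend only on $K$ and on an absolute constant $\kappa\in(0,\frac12]$ chosen in Step 3.

\medskip
{\bf Step 1.} The equation of the difference. Set
\[
\La=\max(|p_1|,|p_2|),\qquad m=\frac{r^3}{(r^2+\La^2)^2},\qquad P=\frac1{\sqrt\tau}+\frac{\sqrt L}\tau\Big(\frac\La{r+\La}\Big)^{\frac12}\mathbf 1_{r\le\sqrt\tau}.
\]
By \eqref{est1}, $\La\le\tau$ and $|\phi_i-p_i|\le Kr^2/2\le r/2$ on $[0,R]$. Evaluating \eqref{eqphi} at $r=0$ gives $\dot p_i=4\lim_{r\to0}\p_r\phi_i/r$. So \eqref{est2} yields $|\dot p_i|\lesssim\sqrt L\,|p_i|/\tau$. Hence $\La$ is locally Lipschitz, and almost everywhere
\begin{equation}\label{mt}
|\p_t\log m|\lesssim\frac{\sqrt L}\tau\frac{\La^2}{r^2+\La^2}\lesssim P .
\end{equation}

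Let $\tphi=\phi_1-\phi_2$, and let $N_i=2\bar\phi_i(\p_r\phi_i)^2/(r^2+|\phi_i|^2)$. Consider a time at which $\La=|p_1|$; the other case is symmetric. Then $m_r/m=d(r,p_1)/r$, and \eqref{eqphi} gives
\[
\tphi_t-\frac{(m\tphi_r)_r}m=\frac{d(r,\phi_1)-d(r,p_1)}r\,\tphi_r+\frac{d(r,\phi_1)-d(r,\phi_2)}r\,\p_r\phi_2-(N_1-N_2).
\]
For all $a,a'\in\CC$ we have $|d(r,a)-d(r,a')|\le6|a-a'|(r^2+|a'|^2)^{-1/2}$. So by \eqref{est1}, the first and third terms on the right are $O(|\tphi_r|+|\tphi|)$. The second term is bounded by
\[
C\frac{|\p_r\phi_2|}{r(r+|p_2|)}\,|\tphi|\lesssim\min\Big(P,\frac1r\Big)|\tphi|,
\]
by \eqref{est1}, \eqref{est2} and $|p_2|\le\La$.

Choose smooth cutoffs $\chi,\zeta$ with values in $[0,1]$, such that $\chi=1$ on $[0,R/2]$, $\chi=0$ on $[R,\infty)$, $\zeta=0$ on $[0,R/4]$ and $\zeta=1$ on $[R/2,1]$. Put $\psi=\chi\tphi$ and $\xi=u_1-u_2$. On $[R/4,R]$ both maps take values in the upper hemisphere. There $|\xi|\asymp|\tphi|$ and $|\tphi_r|\lesssim|\xi|+|\nabla\xi|$. Therefore, on $(0,\infty)$,
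\begin{equation}\label{eqpsi}
\psi_t=\frac{(m\psi_r)_r}m+G,\qquad|G|\lesssim|\psi_r|+P|\psi|+(|\xi|+|\nabla\xi|)\mathbf 1_{[R/2,R]} .
\end{equation}

{\bf Step 2.} Weighted norms. Define
\[
\gamma=\Big(\frac\tau{\tau+r^2}\Big)^\kappa,\qquad d\mu=m\gamma\,dr,\qquad\ell=\mu((0,\infty)),
\]
and write $\|\cdot\|$ for the norm of $L^2(\mu)$. Since $\La\le\tau$,
\begin{equation}\label{mass}
\mu((0,\sqrt\tau))\ge\frac L4,\qquad\mu((\sqrt\tau,\infty))\le\frac1{2\kappa},\qquad d\mu\asymp\tau^\kappa dr\ \text{ on }[R/4,R].
\end{equation}
We decompose $\psi=c(t)+f$ with $\int f\,d\mu=0$, and we put
\begin{gather*}
X=\ell|c|^2,\qquad Y=\|f\|^2+\tau^\kappa\int_B\zeta^2|\xi|^2,\\
\cD=\|f_r\|^2+\tau^\kappa\int_B\zeta^2|\nabla\xi|^2,\qquad\cN=\cD+\frac{X+Y}\tau .
\end{gather*}
Note that $\|\psi\|^2=X+\|f\|^2\le\tau\cN$.

\begin{claim}\label{cl:hardy}
There is an absolute constant $C_*$, independent of $\kappa$, such that
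\begin{gather}
\int\frac{|f|^2}{\tau+r^2}\,d\mu\le2C_*\|f_r\|^2+CL^{-1}\cN,\label{h1}\\
\int P\,(|f|^2+|c|^2)\,d\mu+\int(|f|+|c|)\,|G|\,d\mu\lesssim L^{-\frac12}\cN .\label{h2}
\end{gather}
\end{claim}

To prove the claim, let $f_*=f(\La)$ and $g=f-f_*$. Since $\gamma$ decreases in $r$, an integration by parts gives
\[
\int_\La^\infty|g|^2\gamma r^{-3}dr\le\int_\La^\infty|g||g_r|\gamma r^{-2}dr,\quad\text{hence}\quad\int_\La^\infty|g|^2\gamma r^{-3}dr\le\int_\La^\infty|g_r|^2\gamma r^{-1}dr .
\]
We have $m\asymp1/r$ for $r\ge\La$ and $m\gamma\asymp r^3/\La^4$ for $r\le\La$, with absolute constants. On $(0,\La)$ we use the Poincar\'e inequality in a ball of $\RR^4$. Altogether,
\begin{equation}\label{hardy}
\int\frac{|g|^2}{r^2+\La^2}\,d\mu\le C_*\|f_r\|^2 .
\end{equation}
Since $f$ has mean zero, \eqref{mass} and \eqref{hardy} give
\[
\ell|f_*|\lesssim\int_0^{\sqrt\tau}|g|\,d\mu+\int_{\sqrt\tau}^\infty|f|\,d\mu\lesssim\sqrt\tau\,\|f_r\|+\|f\| .
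\]
So $\ell|f_*|^2\lesssim L^{-1}\tau\cN$, and \eqref{h1} follows from \eqref{hardy}.

Next, the function $P_1=P-\tau^{-1/2}$ satisfies $\int P_1d\mu\lesssim\sqrt L/\tau$ and $(r^2+\La^2)P_1\lesssim\sqrt L\,\tau^{1/4}$. Thus
\[
\int P(|f|^2+|c|^2)d\mu\lesssim\frac{\|\psi\|^2}{\sqrt\tau}+\sqrt L\,\tau^{\frac14}\|f_r\|^2+\frac{\sqrt L}\tau\big(|f_*|^2+|c|^2\big)\lesssim L^{-\frac12}\cN .
\]
This also controls the contribution of $P|\psi|$ to the second integral in \eqref{h2}. By \eqref{mass}, the other terms of $G$ contribute at most $C\|\psi\|(\cD+Y)^{1/2}\lesssim\sqrt\tau\,\cN$. The claim is proved.

\medskip
{\bf Step 3.} Estimate of the remainder. We have
\[
\frac{\gamma_r}\gamma=-\frac{2\kappa r}{\tau+r^2},\qquad\frac{\gamma_t}\gamma=-\frac\kappa\tau+\frac\kappa{\tau+r^2}=-\frac\kappa\tau\,\frac{r^2}{\tau+r^2}.
\]
Using \eqref{eqpsi} and $\int f\,d\mu=0$, we compute
\[
\frac d{dt}\|f\|^2=-2\|f_r\|^2-2\Re\int\bar ff_r\frac{\gamma_r}\gamma\,d\mu+2\Re\int\bar fG\,d\mu+\int|f|^2\Big(\p_t\log m+\frac{\gamma_t}\gamma\Big)d\mu .
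\]
By \eqref{mt} and \eqref{h2}, it follows that
\[
\frac d{dt}\|f\|^2+\frac\kappa\tau\|f\|^2\le(-2+2\kappa)\|f_r\|^2+3\kappa\int\frac{|f|^2}{\tau+r^2}d\mu+CL^{-\frac12}\cN .
\]
We now fix $\kappa=1/(2+6C_*)$. By \eqref{h1}, the right side is at most $-\|f_r\|^2+CL^{-1/2}\cN$.

For $r\ge R/4$ we have $|\xi_t-\Delta\xi|\lesssim|\xi|+|\nabla\xi|$, and $\xi=0$ on $\p B$. So
\[
\frac d{dt}\int\zeta^2|\xi|^2+\int\zeta^2|\nabla\xi|^2\lesssim\int_{r\ge R/4}|\xi|^2\lesssim\tau^{-\kappa}(X+Y).
\]
Multiplying by $\tau^\kappa$ and adding the previous estimate, we get
\begin{equation}\label{dY}
\dot Y+\cD+\frac\kappa\tau Y\le CL^{-\frac12}\cN .
\end{equation}

{\bf Step 4.} Estimate of the degenerate component. Differentiating $\int f\,d\mu=0$ gives
\[
\ell\dot c=-\int f_r\frac{\gamma_r}\gamma\,d\mu+\int G\,d\mu+\int f\Big(\p_t\log m+\frac{\gamma_t}\gamma\Big)d\mu .
\]
Since $m\le1/r$, we have $\|\gamma_r/\gamma\|\lesssim\tau^{-1/2}$ and $\|\gamma_t/\gamma\|+\int|\gamma_t/\gamma|\,d\mu\lesssim\tau^{-1}$. Also $|c|^2\lesssim\tau\cN/L$. Hence, by \eqref{mt} and \eqref{h2},
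\[
\ell|c||\dot c|\lesssim|c|\Big(\frac\cN\tau\Big)^{\frac12}+L^{-\frac12}\cN\lesssim L^{-\frac12}\cN,\qquad|\dot\ell|\,|c|^2\lesssim\int P|c|^2d\mu+\frac{|c|^2}\tau\lesssim L^{-\frac12}\cN .
\]
Therefore
\begin{equation}\label{dX}
|\dot X|\le CL^{-\frac12}\cN .
\end{equation}

{\bf Step 5.} Integration from the blow up time.
Take $\tau_K$ so small that $CL^{-1/2}\le\kappa/4$ in \eqref{dY} and \eqref{dX}. Then
\[
\frac d{dt}(X-Y)\ge\cD+\frac\kappa\tau Y-\frac\kappa2\Big(\cD+\frac{X+Y}\tau\Big)\ge-\frac\kappa{2\tau}(X-Y).
\]
So $\tau^{-\kappa/2}(X-Y)$ is nondecreasing in $t$. Both solutions blow up at $t=0$, and \eqref{est1} gives $|\psi|\lesssim\La+r^2$. Since $\ell\La^2\lesssim\tau$, we get
\[
X\le\|\psi\|^2\lesssim\ell\La^2+\int_0^Rr^4d\mu\lesssim\tau^\kappa .
\]
Thus the limit of $\tau^{-\kappa/2}(X-Y)$ at $t=0$ is not positive. We conclude that $X\le Y$ for $0<\tau\le\tau_K$.

Finally, let $z\in\CC$, and let $\mathcal E$ denote the $\mathcal H$ norm in \eqref{cone}. At $\tau=\tau_K$ we have $\|\psi-z\|^2=\ell|c-z|^2+\|f\|^2$. Using $X\le Y$,
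\[
\sqrt\ell\,|z|\le\|\psi-z\|+\sqrt Y\le2\|\psi-z\|+\tau^{\frac\kappa2}\|\zeta\xi\|_{L^2(B)} .
\]
Write $\psi-z=\chi(\tphi-z)-(1-\chi)z$. Since $m\le r^3/\La^4$, this gives $\|\psi-z\|\lesssim\La^{-2}\mathcal E+\tau^{\kappa/2}|z|$. Also $\|\zeta\xi\|_{L^2}\lesssim\mathcal E+|z|$. For small $\tau_K$, the terms containing $|z|$ are absorbed by the left side, and \eqref{cone} follows.
\end{proof}

\subsection{Proof of Theorem \ref{th:main} (i)}
Fix $\bar u_0\in\cB_K$, with solution $\bar u$ and blow up time $\bar T$. Put $t_*=\bar T-\tau_K$. We use the chart at $\bar u_0$ to identify a neighborhood of $\bar u_0$ with a neighborhood of $0$ in $T_{\bar u_0}\cX$.

The map $\Theta$ is $C^1$ near $\bar u(t_*)$ in $\cX$. Indeed, near $r=0$ we use $\phi=r(1-v_3)/\overline V$, where $V/r$ is continuous and does not vanish. On the rest of $[0,R]$ we use $\phi=rV/(1+v_3)$. Hence $\mathcal F(u_0,t)=\Theta(u(t))$ is $C^1$ near $(0,t_*)$. Also $p=2/\overline{V_r(0)}$ depends continuously on $(u_0,t)$. So the constant in \eqref{cone} is at most some $C_1$, provided that the data and the blow up time of $u_1$ are close to those of $\bar u$.

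By \eqref{dphi}, the derivative of $\Theta$ at $\bar u(t_*)$ extends to a bounded map on equivariant tangent fields in $L^2(B)$. The range of this extension contains $(z,0)$ for every $z\in\CC$. By Lemma \ref{le:dense}, there is therefore a real linear map $J:\CC\to T_{\bar u_0}\cX$ such that
\[
\|\p_{u_0}\mathcal F(0,t_*)Jz-(z,0)\|_{\mathcal H}\le\frac{|z|}{4C_1}.
\]
This map is injective, since \eqref{cone} with $u_1=u_2$ gives $|z|\le C_1\|(z,0)\|_{\mathcal H}$. Let $F=J\CC$, and let $F_0$ be a closed complement of $F$.

Take two data $y_i+Jz_i$ in $\cB_K$, with $y_i\in F_0$ and blow up times $T_i$. Suppose that $(y_i,z_i,T_i)$ lies in a small neighborhood of $(0,0,\bar T)$. Since $\mathcal F$ is $C^1$, \eqref{cone} with $z=z_1-z_2$ gives
\[
|z_1-z_2|\le\frac12|z_1-z_2|+C\big(\|y_1-y_2\|_{C^1}+|T_1-T_2|\big).
\]
On this part of $\cB_K$, the coordinate $z$ is thus a Lipschitz function of $(y,T)$. We extend it to a Lipschitz function on $F_0\times[\bar T-1,\bar T+1]$. Then this part of $\cB_K$ lies in one Lipschitz sheet of codimension one.

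The set $\{(u_0,T(u_0));\ u_0\in\cB_K\}$ is a separable metric space, so countably many of these neighborhoods cover it. Taking the union over $K$ proves the first assertion. Finally, $\cX$ is a complete metric space, and $\cX\setminus\cB=\bigcap_n\{T>n\}$ is a $G_\delta$ set. It is dense by Baire's theorem. \qed

\section{The (Global) case}

We prove Theorem \ref{th:main} (ii). Let $\bb\ne e_3$, and let $b_3<1$ be its last coordinate. The equation $w=0$ with $v(1)=\bb$ has a unique solution $Q^\bb$. It is a bubble $Q_p$, or the constant $-e_3$ if $\bb=-e_3$. It is the only harmonic map in $\cX$, and its energy is $2\pi(1+b_3)$.

\medskip
{\bf Step 1.} Convergence.
Suppose $T=\infty$, and let $t_n\to\infty$. By \eqref{away} and Lemma \ref{le:w}, a subsequence of $u(\cdot,t_n+\cdot)$ satisfies the assumptions of Lemma \ref{le:stat}, with convergence up to $\p B$. Its limit is therefore $Q^\bb$. So $u(t)\to Q^\bb$ smoothly away from the origin. By \eqref{bog} and Lemma \ref{le:w}, $E(u(t);B_\rho)\le\varepsilon_0$ for some $\rho>0$ and all large $t$. Theorem \ref{th:eps} now gives $u(t)\to Q^\bb$ in $C^1(\overline B)$.

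\medskip
{\bf Step 2.} Openness. Every $v\in\cX$ satisfies
\begin{equation}\label{gap}
E(u;B)\ge2\pi\int_0^1|\p_rv_3|\,dr\ge2\pi\big(1+2\max v_3-b_3\big).
\end{equation}
Let $E_*=2\pi(3-b_3)$, which exceeds the energy of $Q^\bb$. In the (Blow up) case, $\max v_3(\cdot,t)\to1$ by Theorem \ref{th:rate}. Since the energy is nonincreasing, $E(u(t);B)\ge E_*$ for all $t<T$. Together with Step 1, this gives
\[
\cX\setminus\cB=\{u_0;\ E(u(t);B)<E_*\text{ for some }t<T(u_0)\}.
\]
This set is open, and it is dense by part (i).

\medskip
{\bf Step 3.} Loops.
Consider a loop in $\cX\setminus\cB$. By compactness, the flow deforms it in finite time into a loop on which $E<E_*$. By \eqref{gap}, all the paths in the new loop avoid $e_3$. Since $S^2\setminus\{e_3\}$ is diffeomorphic to a plane, the loop is contractible in $\cX$. \qed

\appendix
\section{Range of the linearized flow}

The following lemma is a standard consequence of backward uniqueness \cite{LM}. We give the proof because the initial data are only $C^1$.

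\begin{lemma}\label{le:dense}
Let $u_0\in\cX$ and $0<t_*<T$. The range of the derivative of $u_0\mapsto u(t_*)$ is dense in the space of equivariant $L^2(B)$ tangent fields along $u(t_*)$.
\end{lemma}

\begin{proof}
The linearized equation is $D_t\xi=-\mathcal A\xi+\mathcal R\xi$, with zero boundary value, where
\[
\mathcal A=-\sum_iD_iD_i,\qquad\mathcal R\xi=|\nabla u|^2\xi-\sum_i(\xi\cdot\p_iu)\p_iu .
\]
The operator $\mathcal R$ is symmetric and bounded on $[0,t_*]$. Norms and scalar products below are those of $L^2(B)$.

Suppose that an equivariant tangent field $\eta(t_*)\ne0$ is orthogonal to the range. Solve $D_t\eta=\mathcal A\eta-\mathcal R\eta$ backward on $(0,t_*]$, with zero boundary value. Then $\eta$ is equivariant, and $\langle\xi(t),\eta(t)\rangle=0$ for every linearized solution with $\xi(0)\in T_{u_0}\cX$.

The curvature term satisfies $|[D_t,D_i]\eta|\lesssim|u_t||\nabla u||\eta|\lesssim t^{-1/2}|\eta|$. For $t<t_*$, and as long as $\eta\ne0$, the quotient $N=\|D\eta\|^2/\|\eta\|^2$ satisfies
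\[
\frac12\dot N\|\eta\|^2=\big\langle(\mathcal A-N)\eta,\,(\mathcal A-N)\eta-\mathcal R\eta\big\rangle+\sum_i\langle[D_t,D_i]\eta,D_i\eta\rangle\ge-Ct^{-\frac12}(1+N)\|\eta\|^2 .
\]
Also $|\frac d{dt}\log\|\eta\|^2|\le2N+C$. Hence, as $t$ decreases to $0$, the field $\eta(t)$ stays bounded in $H^1$ and bounded away from zero in $L^2$. A subsequence converges in $L^2$ to a nonzero equivariant tangent field along $u_0$. This field is orthogonal to $T_{u_0}\cX$, which is dense among such fields. This is a contradiction.
\end{proof}

\end{document}
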